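\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\fr}{\mathfrak{f}}
\newcommand{\res}{\llcorner}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Plateau's laws for perimeters of Minkowski type]{A monotonicity formula and Plateau's laws\\ for nonlocal perimeters of Minkowski type}
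\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $r$-perimeter of a partition is the volume of the $r$-neighborhood of its interfaces, divided by $2r$. This functional is neither local nor scale invariant. We show that its minimizers nevertheless satisfy the monotonicity formula of minimal surfaces, with no error term, in every dimension and for any number of phases.

We then determine all the entire minimizers in dimensions two and three. Besides the trivial one, they are the flat interface, the triple junction and, in space, the tetrahedral junction. They coincide exactly with these cones, except in an explicit cavity along the edges, where they are arbitrary. The same three configurations are rigid in every dimension. As a consequence, minimizers in three-dimensional domains obey Plateau's laws at the scale $r$.
\end{abstract}

\maketitle
\tableofcontents

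\section{Introduction}

The $r$-perimeter measures an interface by the volume of its $r$-neighborhood. It was proposed in \cite{BKLMP} as a regularizer for images that tolerates finely oscillating contours, and its gradient flow was studied in \cite{CMP}. A weighted version has since reappeared in machine learning, as the regularizing term of adversarial training \cite{BGM}. Segmentation and classification usually involve more than two phases; see \cite{GJK} for the multiclass problem.

The systematic study of minimizers was started by Cesaroni, Dipierro, Novaga and Valdinoci \cite{CDNV}. They proved existence, isoperimetric and density estimates, constructed planelike minimizers, and classified the entire minimizers on the line. They asked for a classification in higher dimensions and for a regularity theory. They also identified a basic obstacle: without scale invariance or a local extension problem, the usual routes to a monotonicity formula are closed.

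In this paper we prove that the classical monotonicity formula does hold, for any number of phases. We use it to classify all the entire minimizers in the plane and in space, including those with junctions.

For the classical perimeter, the structure of junctions in $\R^3$ is the content of Taylor's theorem \cite{T}. See \cite{D} for entire minimizers, and \cite{Si,CES} for higher dimensions. For fractional perimeters, partial regularity of clusters is proved in \cite{CM}, and planar cones are classified in \cite{CN} for exponents close to one. Planar triple junctions of Allen--Cahn systems are studied in \cite{AG,SS,G}. For the $r$-perimeter, \cite{BGM} provides a minimizer with $C^{1,1/3}$ boundary in the case of two phases. We know of no earlier monotonicity formula for this functional, and of no result on its junctions.

\subsection{The nonlocal perimeter of a partition}

We fix $n\ge2$, $N\ge2$ and $r>0$, and we write
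\[
E\oplus B_r:=\bigcup_{x\in E}B_r(x),\qquad E\ominus B_r:=\{x: B_r(x)\subseteq E\}.
\]
A \emph{partition} $\cE=(E_1,\dots,E_N)$ consists of measurable sets, possibly empty, which are disjoint and cover $\R^n$ up to null sets. As in \cite{CDNV}, each $E_i$ is identified with its points of density one. With $\partial\cE:=\bigcup_i\partial E_i$, we define
\[
\Per_r(\cE,\Omega):=\frac1{2r}\,|S\cap\Omega|,\qquad S:=\partial\cE\oplus B_r.
\]
For $N=2$ this is the functional of \cite{CDNV}. The \emph{cores} of $\cE$ are the sets $A_i:=E_i\ominus B_r$. They are closed, their mutual distances are at least $2r$, and $S=\R^n\setminus\bigcup_iA_i$.

\begin{definition}
A partition $\cE$ is a \emph{minimizer} in a bounded domain $\Omega$ if $\Per_r(\cE,\Omega)\le\Per_r(\cF,\Omega)$ for all partitions $\cF$ that agree with $\cE$ outside $\Omega\ominus B_r$. It is a \emph{Class~A minimizer} if it is a minimizer in every ball.
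\end{definition}

\subsection{The monotonicity formula}

\begin{theorem}\label{MONO}
Let $\cE$ be a minimizer in $\Omega$, and let $B_{R_0+5r}(x_0)\subseteq\Omega$. Then the function
\[
R\longmapsto\frac{\Per_r(\cE,B_R(x_0))}{R^{n-1}}
\]
is nondecreasing in $(0,R_0]$.
\end{theorem}

In particular, if $x_0\in\partial\cE$, then $\Per_r(\cE,B_R(x_0))\ge\frac12|B_1|R^{n-1}$ for $r\le R\le R_0$.

The reason for Theorem~\ref{MONO} is that the boundaries of the cores are matched to each other by an area-preserving map, along segments of length $2r$. For smooth sets this follows from the first variation computed in \cite{CMP}, and it is akin to the transport duality for the adversarial risk \cite{PJ}. We prove it with no regularity assumption. Along each segment the Jacobian is log-concave, as in displacement convexity \cite{Mc}, so it is smallest at the two ends. This fact plays the role that Modica's inequality has for the Allen--Cahn equation \cite{Mo}.

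\subsection{Class~A minimizers}

Let $1\le m\le\min\{n+1,N\}$, and let $u_1,\dots,u_m\in\R^n$ be the vertices of a regular simplex with unit edges and barycenter at the origin. The \emph{simplicial cone with $m$ cells} is the partition into the sets
\[
C_i:=\{x: u_i\cdot x\ge u_j\cdot x\ \text{ for all } j\le m\}.
\]
Its interface is empty if $m=1$ and a hyperplane if $m=2$. If $m=3$, it consists of three half-hyperplanes meeting at $120^\circ$. If $m=4$, it is the cone over the edges of a regular tetrahedron, times $\R^{n-3}$.

\begin{definition}
A partition $\cE$ is a \emph{standard junction with $m$ phases} if, up to a translation and a relabeling, there is a simplicial cone such that
\[
E_i\supseteq(C_i+2ru_i)\oplus B_r\qquad\text{for } i=1,\dots,m.
\]
\end{definition}

For $m=2$ these are the partitions into two half-spaces. For $m\ge3$ the sets on the right fill the cells $C_i$, except for a cavity along the edges of the cone, and in this cavity $\cE$ is arbitrary. For instance, if $n=2$ and $m=3$, the cavity is the region enclosed by three mutually tangent discs of radius $r$.

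\begin{proposition}\label{CALIB}
Every standard junction is a Class~A minimizer. Its cores are $C_i+2ru_i$ for $i\le m$, and the other cores are empty.
\end{proposition}

Our main result is the converse.

\begin{theorem}\label{CLASS}
Let $n\le3$. Then every Class~A minimizer is a standard junction.
\end{theorem}

It follows from a rigidity result that holds in all dimensions. A \emph{blow-down} of $\cE$ is a limit in $L^1_{\rm loc}$ of the partitions $\cE/R_k$, with $R_k\to\infty$.

\begin{theorem}\label{RIGID}
Let $\cE$ be a Class~A minimizer in $\R^n$. Suppose that one of its blow-downs is a simplicial cone with $m\le4$ cells. Then $\cE$ is a standard junction with $m$ phases.
\end{theorem}

The conclusion is exact, not only asymptotic. In particular, no further phase can have a core hidden along the interfaces or at the junction. When $N=2$ and $n\le7$, all blow-downs are trivial or flat by Simons' theorem, so Theorem~\ref{RIGID} also contains the Bernstein property raised in \cite{CDNV}. Our concern here is with junctions, for which there is no comparison principle.

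The proof starts from a finite version of the paired calibrations of \cite{LM}: the translated cores $A_i-2ru_i$ do not overlap. The volume that they leave uncovered is an excess, which vanishes on the standard junction. A formula of Weiss type \cite{W} bounds this excess by a height excess, with the optimal constant. We then linearize, in the spirit of \cite{Si,CES}, and conclude with a Gaussian Poincar\'e inequality on the cone. Since nothing is known beforehand about the smoothness of the interfaces, the linearization is carried out directly on sets. The restriction $m\le4$ is needed only in Lemma~\ref{POINC}.

\subsection{Plateau's laws at the scale $r$}

The classification describes all minimizers, away from the boundary of the domain, at the scale on which the functional is nonlocal.

\begin{corollary}\label{LOCAL}
Let $n\le3$ and $\eta\in(0,1)$. There is $\Lambda$, depending only on $\eta$ and $N$, with the following property. If $\cE$ is a minimizer in $B_{\Lambda r}(x_0)$, then there is a standard junction whose cores $A_i^0$ satisfy
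\[
A_i^0\ominus B_{\eta r}\subseteq A_i\subseteq A_i^0\oplus B_{\eta r}\qquad\text{in } B_{r/\eta}(x_0),\quad\text{for all } i.
\]
\end{corollary}

Thus at most $n+1$ cores meet $B_{r/\eta}(x_0)$, and they are arranged according to Plateau's laws. By Proposition~\ref{CALIB}, such a statement can hold only for the cores, and not for the sets $E_i$. We do not obtain a rate for $\Lambda$ in terms of $\eta$.

\subsection{Organization of the paper}

Section~\ref{S2} contains the first variation and the proof of Theorem~\ref{MONO}. Blow-downs are studied in Section~\ref{S3}. In Section~\ref{S4} we prove Proposition~\ref{CALIB} and the formula of Weiss type. Section~\ref{S5} deals with the linearized problem, and Section~\ref{S6} with the proofs of Theorems~\ref{CLASS} and~\ref{RIGID} and of Corollary~\ref{LOCAL}. Unless stated otherwise, $C$ depends only on $n$ and $N$.

\section{The first variation and the monotonicity formula -- Proof of Theorem~\ref{MONO}}\label{S2}

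We set $\ell:=2r$, and we call a family of $N$ sets \emph{separated} if their mutual distances are at least $\ell$. If $\cE$ is a minimizer in $\Omega$, then
\begin{equation}\label{MAX}
\sum_i|A_i'\cap\Omega|\le\sum_i|A_i\cap\Omega|
\end{equation}
for every separated family $A'$ that agrees with $A$ outside a compact subset of $\Omega$ at distance more than $\ell$ from $\partial\Omega$. Indeed, the sets $(A_i'\oplus B_r)\cup\big(E_i\setminus\bigcup_j(A'_j\oplus B_r)\big)$ form a competitor whose cores contain the $A_i'$. Conversely, if the cores satisfy \eqref{MAX} in every ball, then $\cE$ is a Class~A minimizer.

From now on we use only that $A$ is a closed separated family satisfying \eqref{MAX}. We assume that it does so in every ball, and we comment on the local case at the end of the section. We also leave aside the trivial case $S=\varnothing$.

A \emph{bridge} of type $(i,j)$, with $i\ne j$, is a segment $[p,q]$ with $p\in A_i$, $q\in A_j$ and $|q-p|=\ell$. We denote its midpoint by $z$ and its direction by $\nu:=(q-p)/\ell$. The closed set of these midpoints is called $M_{ij}$.

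The open set $\{\dist(\cdot,\bigcup_{j\ne i}A_j)>\ell\}$ can be added to $A_i$ without losing separation. By \eqref{MAX}, and since $A_i$ is closed,
\begin{equation}\label{FULL}
\Big\{\dist\Big(\cdot,\bigcup_{j\ne i}A_j\Big)>\ell\Big\}\subseteq A_i.
\end{equation}
Hence every point of $\partial A_i$ is an endpoint of a bridge.

Let $\mathbf 1_1,\dots,\mathbf 1_N$ be the canonical basis of $\R^N$. To a point $x=(1-s)p+sq$ of a bridge of type $(i,j)$ we attach $b:=(1-s)\mathbf 1_i+s\mathbf 1_j$. To $x\in A_i$ we attach $b:=\mathbf 1_i$. For any two such points,
\begin{equation}\label{LIP}
2|x-x'|^2\ge\ell^2|b-b'|^2.
\end{equation}
To see this, let $P$ be the random point equal to $p$ or $q$ with probabilities $1-s$ and $s$, or $P=x$ if $x\in A_i$. Let $P'$ be defined likewise for $x'$, independently. Then $\mathrm{Var}\,P=\ell^2(1-|b|^2)/2$, and $P,P'$ lie in different cores with probability $1-b\cdot b'$. Therefore
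\[
|x-x'|^2=\mathbb E|P-P'|^2-\mathrm{Var}\,P-\mathrm{Var}\,P'\ge\tfrac{\ell^2}2|b-b'|^2.
\]
If $x=x'$, then $b=b'$ and equality holds, so $P=P'$ whenever they lie in the same core. It follows that the open bridges are pairwise disjoint and contained in $S$.

We shall translate the cores by vectors $u_1,\dots,u_N\in\R^n$ such that
\begin{equation}\label{GRAM}
\Big|\sum_ib_iu_i\Big|^2\le\frac{|b|^2}2\qquad\text{for all } b\in\R^N.
\end{equation}
The choice $u_i=0$ is allowed. Given also $a\in\R^n$, we set
\[
U_i:=A_i-a-\ell u_i,\qquad H:=\R^n\setminus\bigcup_iU_i,\qquad e_{ij}:=u_j-u_i.
\]
On a bridge of type $(i,j)$ we write
\[
\tilde p:=p-a-\ell u_i,\qquad\tilde q:=q-a-\ell u_j,\qquad w:=\nu-e_{ij},\qquad x_s:=(1-s)\tilde p+s\tilde q.
\]
Then $\tilde q-\tilde p=\ell w$. Since $|e_{ij}|\le1$, we also have $w\cdot\nu=1-e_{ij}\cdot\nu\ge|w|^2/2$.

\begin{proposition}\label{FIRST}
There are Radon measures $\mu_{ij}=\mu_{ji}$ on $M_{ij}$ with the following properties.
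\begin{itemize}
\item[(i)] For every $i$ and every compactly supported Lipschitz field $V$,
\[
\int_{A_i}\dv V=\sum_{j\ne i}\int_{M_{ij}}V(p)\cdot\nu\,d\mu_{ij}.
\]
\item[(ii)] If \eqref{GRAM} holds, then the sets $U_i$ are disjoint up to null sets, and for every continuous $\psi\ge0$,
\[
\int_H\psi\ge\ell\sum_{i<j}\int_{M_{ij}}\int_0^1\psi(x_s)\,w\cdot\nu\,ds\,d\mu_{ij}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
{\bf Step 1: the set of midpoints.} For two bridges of type $(i,j)$, the inequalities $|q'-p|\ge\ell$ and $|q-p'|\ge\ell$ amount to
\[
r^2|\nu-\nu'|^2+2r\,|(z-z')\cdot(\nu+\nu')|\le|z-z'|^2.
\]
So $\nu$ is a $\frac1r$-Lipschitz function on $M_{ij}$, and $|(z-z')\cdot\nu|\le|z-z'|^2/r$. By Whitney's extension theorem \cite[Chapter~VI]{St}, there is a $C^{1,1}$ function which vanishes on $M_{ij}$ and has gradient $\nu$ there. Thus $M_{ij}$ lies in a $C^{1,1}$ hypersurface with normal $\nu$. At $\Hn$-almost every $z\in M_{ij}$, the tangential differential $K(z)$ of $\nu$ is symmetric, with eigenvalues in $[-\frac1r,\frac1r]$. The map $(z,t)\mapsto z+t\nu$ has Jacobian $|J|$, where
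\[
J(z,t):=\det\big(I+tK(z)\big).
\]
The function $J(z,\cdot)$ is nonnegative and log-concave on $[-r,r]$. Note also that $|\partial A_i|=0$.

\smallskip
{\bf Step 2: the boundary measure.} For $z\in M_{ij}$ let
\[
\lambda(z):=\sup\{t\ge0: B_t(p-t\nu)\subseteq A_i\},\qquad\theta_{ij}(z):=J(z,-r)\,\chi_{\{\lambda(z)>0\}}.
\]
If $\lambda(z)>0$, then $[p,q]$ is the only bridge that starts at $p$, since $B_\ell(q)$ must be tangent to the interior ball.

Let $d_i:=\dist(\cdot,\R^n\setminus A_i)$. If $x$ is interior to $A_i$, a nearest point $p\in\partial A_i$ starts a bridge. By the same tangency, $x=p-t\nu$ with $t=d_i(x)\le\lambda(z)$. Conversely, if $0<t<\lambda(z)$, then $p$ is the only point of $\partial A_i$ nearest to $p-t\nu$. Hence $(z,t)\mapsto p-t\nu$, with $z\in\bigcup_jM_{ij}$ and $0<t<\lambda(z)$, parametrizes almost all of $A_i$ injectively. In these coordinates $d_i=t$ and $\nabla d_i=-\nu$.

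By the area formula and dominated convergence, for $\psi\in C_c(\R^n)$,
\begin{equation}\label{LAYER}
\lim_{t\searrow0}\frac1t\int_{A_i\cap\{d_i<t\}}\psi=\sum_{j\ne i}\int_{M_{ij}}\psi(p)\,\theta_{ij}\,d\Hn.
\end{equation}
In the same way, integrating $\min\{d_i/t,1\}\dv V$ by parts and letting $t\searrow0$, we obtain (i) with $\mu_{ij}:=\theta_{ij}\Hn\res M_{ij}$.

\smallskip
{\bf Step 3: the symmetry $\mu_{ij}=\mu_{ji}$.} Let $Z\subseteq M_{ij}\cap\{\lambda>0\}$ be compact, and let $Q$ be the set of the corresponding endpoints $q$. For small $t>0$ we add to $A_i$ the set
\[
P_t:=\{p+s\nu: z\in Z,\ 0<s\le t\}\subseteq S,
\]
and we remove $P_t\oplus B_\ell$ from the other cores. The new family is separated, and the volume gained is $t\mu_{ij}(Z)+o(t)$.

A point $x\in A_k$, with $k\ne i$, satisfies $\dist(x,A_i)\ge\ell+d_k(x)$. So, if it is removed, then $d_k(x)<t$. As $t\searrow0$, the removed points accumulate only on $Q$, because the bridges of $Z$ are the only ones that start at their endpoints $p$. We apply \eqref{LAYER} with functions $\psi$ that equal $1$ near $Q$ and decrease to $\chi_Q$. It shows that the volume lost is at most
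\[
t\sum_{k\ne j}\mu_{jk}\big(\{\text{bridges that start in } Q\}\big)+o(t).
\]
A bridge that starts in $Q$ and has $\theta_{jk}>0$ is the only one that starts at that point, so it is a bridge of $Z$, reversed. Thus \eqref{MAX} gives $\mu_{ij}(Z)\le\mu_{ji}(Z)$. By inner regularity and by exchanging $i$ and $j$, we get $\mu_{ij}=\mu_{ji}$.

In particular, $J(z,-r)=J(z,r)=\theta_{ij}(z)$ for $\mu_{ij}$-almost every $z$. By log-concavity,
\begin{equation}\label{MODICA}
J(z,t)\ge\theta_{ij}(z)\qquad\text{for } |t|\le r.
\end{equation}

\smallskip
{\bf Step 4: proof of (ii).} Replace $u_i$ by $\kappa u_i$, with $\kappa<1$. By \eqref{LIP} and \eqref{GRAM}, the map $x\mapsto x-a-\kappa\ell\sum_ib_i(x)u_i$ is injective on the union of the cores and the bridges. So the sets $U_i$ are disjoint, and the map $(z,s)\mapsto x_s$ is injective from $\bigcup_{i<j}M_{ij}\times(0,1)$ into $H$. Its Jacobian is
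\[
\ell\,(1-\kappa e_{ij}\cdot\nu)\,J\big(z,(2s-1)r\big).
\]
The area formula and \eqref{MODICA} give (ii) for the vectors $\kappa u_i$. We conclude by letting $\kappa\nearrow1$, first for compactly supported $\psi$.
\end{proof}

We abbreviate $\mu_i:=\sum_{j\ne i}\mu_{ij}$ and $\mu:=\sum_{i<j}\mu_{ij}$. For a function $F$ of $x$ and of the bridge, we write
\[
\langle F\rangle:=\int\!\!\int_0^1F(x_s)\,ds\,d\mu.
\]
By (i), for compactly supported Lipschitz fields $V_1,\dots,V_N$,
\begin{equation}\label{ID}
\sum_i\int_{U_i}\dv V_i=\int\big(V_i(\tilde p)-V_j(\tilde q)\big)\cdot\nu\,d\mu,
\end{equation}
where $(i,j)$ on the right is the type of the bridge. If all the $V_i$ are equal to a smooth field $V$, this becomes
\begin{equation}\label{IDH}
\int_H\dv V=\ell\,\langle\nu\cdot DV\,w\rangle.
\end{equation}

The competitors used above differ from $A$ only near the endpoints of the bridges under consideration. Therefore, when $a=0$ and $u_i=0$, Proposition~\ref{FIRST} and \eqref{IDH} also hold for a minimizer in $\Omega$, with test functions supported in $\Omega$ at distance at least $5r$ from $\partial\Omega$.

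\begin{proof}[Proof of Theorem~\ref{MONO}]
We take $x_0=a=0$ and $u_i=0$, so that $H=S$ and $w=\nu$. Let $\varphi\ge0$ be smooth, nonincreasing, constant near $0$ and zero on $[1,\infty)$. We evaluate $\varphi$ and $\varphi'$ at $|x|/R$. By \eqref{IDH} with $V=\varphi\,x$, and by Proposition~\ref{FIRST}(ii),
\[
\int_S\Big(n\varphi+\frac{|x|}R\varphi'\Big)=\ell\,\Big\langle\varphi+\varphi'\,\frac{(x\cdot\nu)^2}{R|x|}\Big\rangle\le\ell\,\langle\varphi\rangle\le\int_S\varphi.
\]
Consequently,
\[
\frac d{dR}\Big(R^{1-n}\int_S\varphi\Big)=-R^{-n}\int_S\Big((n-1)\varphi+\frac{|x|}R\varphi'\Big)\ge0.
\]
It remains to let $\varphi$ increase to $\chi_{[0,1)}$.
\end{proof}

\section{Blow-down limits}\label{S3}

Emptying $B_{R+\ell}$ and then adding $B_R$ to $A_1$ gives a competitor in \eqref{MAX}. Together with Proposition~\ref{FIRST}(ii), this shows that
\begin{equation}\label{GROWTH}
|S\cap B_R|\le C\ell R^{n-1}\quad\text{and}\quad\mu(B_R)\le CR^{n-1}\qquad\text{for } R\ge\ell.
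\end{equation}
In particular, $E_i$ and $A_i$ have the same blow-downs. Moreover, \eqref{ID} and \eqref{IDH} extend to fields with Gaussian decay.

We also need to glue competitors. Let $A'$ be any separated family, let $S':=\R^n\setminus\bigcup_iA_i'$, and let $Z:=B_{\rho+\ell}\setminus B_\rho$. The family that equals $A_i'$ in $B_\rho$, $A_i\cap A_i'$ in $Z$ and $A_i$ elsewhere is separated. Hence
\begin{equation}\label{GLUE}
|S\cap B_{\rho+\ell}|\le|S'\cap B_{\rho+\ell}|+\sum_i|(A_i'\setminus A_i)\cap Z|.
\end{equation}

For a partition $\cF$ of locally finite perimeter, let $\partial^*\cF$ be the union of the reduced boundaries, and let $\Per(\cF,O):=\Hn(\partial^*\cF\cap O)=\frac12\sum_i\Per(F_i,O)$.

\begin{lemma}\label{BLOW}
Let $R_k\to\infty$, $\ell_k:=\ell/R_k$, $A_i^k:=A_i/R_k$ and $S^k:=S/R_k$. Along a subsequence, $A^k$ converges in $L^1_{\rm loc}$ to a conical partition $\cF$, which minimizes $\Per$ under compactly supported changes. Moreover, $\ell_k^{-1}\chi_{S^k}\,dx\rightharpoonup\Hn\res\partial^*\cF$.
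\end{lemma}

\begin{proof}
By Proposition~\ref{FIRST}, for every open set $O$,
\[
\frac12\sum_i\Per(A_i^k,O)\le\ell_k^{-1}|S^k\cap(O\oplus B_{2\ell_k})|.
\]
With \eqref{GROWTH}, this gives convergence to a partition $\cF$, and $\Per(\cF,O)\le\liminf\ell_k^{-1}|S^k\cap O|$.

Let $\cG$ be a partition that agrees with $\cF$ outside $B_\rho$, and let $\rho<\rho'<\rho''$. By \cite{BCG}, $\cG$ is the limit in $L^1(B_{\rho''})$ of polyhedral partitions whose perimeters in $B_{\rho''}$ converge to that of $\cG$. For polyhedral interfaces, area and Minkowski content coincide. So a diagonal argument gives $\ell_k$-separated families that converge to $\cG$ in $L^1(B_{\rho'})$, and whose complements $S'^k$ satisfy
\[
\limsup\ell_k^{-1}|S'^k\cap B_{\rho'}|\le\Per(\cG,B_{\rho''}).
\]
There are at least $(\rho'-\rho)/(2\ell_k)$ disjoint annuli of width $\ell_k$ in $B_{\rho'}\setminus B_\rho$. For one of them, the last term in \eqref{GLUE} is $o(\ell_k)$. Letting $\rho''\searrow\rho$, we find
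\[
\limsup\ell_k^{-1}|S^k\cap B_\rho|\le\Per(\cG,\overline{B_\rho}).
\]
This proves that $\cF$ is minimizing. The choice $\cG=\cF$ gives the convergence of the measures.

By Theorem~\ref{MONO}, $\rho^{1-n}\Per(\cF,B_\rho)$ does not depend on $\rho$. The classical monotonicity formula for the stationary varifold $\partial^*\cF$ then shows that $x$ is tangent to it almost everywhere. Hence each $F_i$ is a cone.
\end{proof}

\section{Calibrations and a formula of Weiss type -- Proof of Proposition~\ref{CALIB}}\label{S4}

We now fix $m\ge2$. A \emph{frame} is a pair $\fr=(u,a)$, where $a\in\R^n$ and $u_1,\dots,u_m$ are the vertices of a centered regular simplex with unit edges. We put $u_i:=0$ for $i>m$. Then \eqref{GRAM} holds, because
\[
2\Big|\sum_ib_iu_i\Big|^2=\sum_{i\le m}b_i^2-\frac1m\Big(\sum_{i\le m}b_i\Big)^2.
\]
For distinct $i,j\le m$ we have $|e_{ij}|=1$ and $u_i\cdot e_{ij}=-\frac12$. Moreover, $e_{ij}$ is the outer normal of $C_i$ on the \emph{face} $C_{ij}:=C_i\cap C_j$. If $i$ or $j$ exceeds $m$, then $|e_{ij}|<1/\sqrt2$. We define
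\[
h(x):=\max_{j\le m}u_j\cdot x,\qquad\delta_i(x):=h(x)-u_i\cdot x\qquad(i=1,\dots,N).
\]
The functions $\delta_i$ are nonnegative, $1$-homogeneous and $1$-Lipschitz. For $i\le m$ we have $C_i=\{\delta_i=0\}$.

\begin{proof}[Proof of Proposition~\ref{CALIB}]
The case $m=1$ is trivial. Let $A_i^0:=C_i+\ell u_i$ for $i\le m$, and $A_i^0:=\varnothing$ for $i>m$. This family is separated, since $e_{ij}\cdot(q-p)\ge\ell$ for $p\in A_i^0$ and $q\in A_j^0$. Furthermore,
\begin{equation}\label{TIGHT}
\text{every } x\notin A_i^0\text{ is at distance less than }\ell\text{ from some } A_j^0\text{ with } j\ne i.
\end{equation}
Indeed, let $y:=x-\ell u_i$, and choose $j\le m$ with $y\in C_j$. For $t\in[0,1]$, the point $\ell u_j+(1-t)y$ belongs to $A_j^0$, and its distance from $x$ is $|\ell e_{ij}-ty|$. This is less than $\ell$ for small $t>0$, because either $|e_{ij}|<1$ or $e_{ij}\cdot y=\delta_i(y)>0$.

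The cores of a standard junction contain the $A_i^0$, so by \eqref{TIGHT} they are equal to them. Let $A'$ be a separated family that agrees with $A^0$ outside a ball. The sets $A_i'-\ell u_i$ are disjoint up to null sets, by the first part of Step~4 above, which uses only separation. The sets $A_i^0-\ell u_i$ tile $\R^n$. Thus
\[
\sum_i\int(\chi_{A_i'}-\chi_{A_i^0})=\int\Big(\sum_i\chi_{A_i'-\ell u_i}-1\Big)\le0,
\]
which is \eqref{MAX}.
\end{proof}

Let $g_R(x):=R^{1-n}e^{-|x|^2/(2R^2)}$. For a given frame, we measure the tilt, the uncovered volume and the height by
\[
\sT(R):=\langle g_R\,w\cdot\nu\rangle,\qquad\sH(R):=\frac1\ell\int_Hg_R,\qquad\sD(R):=\frac1{R^2}\sum_i\int_{U_i}\delta_i\,g_R.
\]
By Proposition~\ref{FIRST}(ii), $\sT\le\sH$.

\begin{proposition}\label{WEISS}
For every frame and every $R\ge\ell$,
\begin{equation}\label{WEQ}
(\sH-\sD)'(R)\ge-\frac{C\ell}{R^2}\,\sT(2R).
\end{equation}
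If one blow-down is a simplicial cone with $m$ cells, then, for every frame and every $R\ge\ell$,
\begin{equation}\label{CACC}
\sT(R)\le\sH(R)\le\sD(R)+C\ell\int_R^\infty\frac{\sT(2s)}{s^2}\,ds.
\end{equation}
\end{proposition}

\begin{proof}
We write $g=g_R$ and $e=e_{ij}$. Since $R\,\partial_Rg=g-\dv(gx)$, identity \eqref{IDH} gives
\[
R\,\sH'=\sH-\sT+R^{-2}\big\langle g\,(x\cdot\nu)(x\cdot w)\big\rangle\ge R^{-2}\big\langle g\,(x\cdot\nu)(x\cdot w)\big\rangle.
\]
Let $G(x):=(x\cdot\nu)g(x)$ and $\delta^s:=(1-s)\delta_i+s\delta_j$. By the homogeneity of $\delta_i$ and by \eqref{ID},
\[
R\,\sD'=-R^{-2}\sum_i\int_{U_i}\dv(\delta_i\,g\,x)=R^{-2}\int\!\!\int_0^1\frac d{ds}\big[\delta^s(x_s)\,G(x_s)\big]\,ds\,d\mu.
\]
We have $\delta_j-\delta_i=-x\cdot e$, $|\partial_w\delta^s|\le|w|$ and $0\le\delta^s\le|x|$. Moreover,
\[
\partial_wG=g\,\big(w\cdot\nu-R^{-2}(x\cdot\nu)(x\cdot w)\big).
\]
Therefore
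\[
R\,\sD'\le R^{-2}\Big\langle g\,\Big[-(x\cdot e)(x\cdot\nu)+\ell\,|w|\,|x\cdot\nu|\Big(1+\frac{|x|^2}{R^2}\Big)+\ell\,|x|\,w\cdot\nu\Big]\Big\rangle.
\]
When we subtract this from the inequality for $R\,\sH'$, the leading terms add up to $(x\cdot\nu)^2$, because $w+e=\nu$. This square absorbs the second term, by Young's inequality. Using $|w|^2\le2w\cdot\nu$ and $\ell\le R$, we are left with
\[
R\,(\sH-\sD)'\ge-\frac{C\ell}R\Big\langle\Big(1+\frac{|x|}R\Big)^4g_R\,w\cdot\nu\Big\rangle\ge-\frac{C\ell}R\,\sT(2R).
\]
This is \eqref{WEQ}.

Suppose now that $A/R_k$ converges to a simplicial cone $\cF$ with $m$ cells. It need not have the orientation of the frame. We write
\[
\ell\,\sH(R)=\int_Sg_R(x-a)\,dx+\sum_i\int_{A_i}\big(g_R(x-a)-g_R(x-a-\ell u_i)\big)\,dx.
\]
By Lemma~\ref{BLOW} and \eqref{GROWTH},
\[
\sH(R_k)\to\int_{\partial^*\cF}g_1\,d\Hn-\sum_i\int_{F_i}(u_i\cdot x)\,g_1,\qquad\sD(R_k)\to\sum_i\int_{F_i}(h-u_i\cdot x)\,g_1.
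\]
On the other hand,
\[
\int h\,g_1=-\sum_{i\le m}\int_{C_i}u_i\cdot\nabla g_1=\sum_{i<j\le m}\int_{C_{ij}}g_1\,d\Hn=\int_{\partial^*\cF}g_1\,d\Hn.
\]
So $(\sH-\sD)(R_k)\to0$. Integrating \eqref{WEQ} from $R$ to $R_k$ gives \eqref{CACC}.
\end{proof}

\section{The linearized problem}\label{S5}

In this section we assume that one blow-down is a simplicial cone with $m\ge2$ cells, so that \eqref{CACC} holds. The \emph{excess} with respect to a frame $\fr$ is defined by
\[
X(R,\fr)^2:=R^{1-n}\int_{B_R}w\cdot\nu\,d\mu+R^{-1-n}\sum_i\int_{A_i\cap B_R}\delta_i(x-a-\ell u_i)\,dx.
\]
To control the tail in \eqref{CACC}, we also set
\[
X^*(R,\fr):=\sup_{s\ge R}\,(R/s)^{1/4}X(s,\fr).
\]
These quantities do not change if $a$ is replaced by its projection on the span of the $u_i$. If $R\ge\ell$ and $|a|\le R$, they are bounded by $C$. In this case, summing over dyadic annuli, we find
\begin{equation}\label{COMP}
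\frac{X(R,\fr)^2}C\le\sT(R)+\sD(R),\qquad\sT(s)+\sD(s)\le C\Big(\frac sR\Big)^{1/2}X^*(R,\fr)^2\quad\text{for } s\ge R.
\end{equation}

\begin{lemma}\label{FRAME}
If $R\ge\ell$ and $|a|,|a'|\le R$, then $X(R,\fr')\le C\big(X(R,\fr)+\tau\big)$, where $\tau:=|u-u'|+|a-a'|/R$. The same holds for $X^*$.
\end{lemma}

\begin{proof}
Since $2w\cdot\nu=|\nu-e_{ij}|^2+1-|e_{ij}|^2$, we have $w'\cdot\nu\le2w\cdot\nu+C\tau^2$. By \eqref{GROWTH}, this takes care of the first term of the excess.

The integrand in the second term is $\beta^+$, where $\beta(x):=\max_{j\le m,\,j\ne i}e_{ij}\cdot(x-a-\ell u_i)$. In $B_R$ we have $|\beta'-\beta|\le t:=C\tau R$, and so $(\beta')^+\le2\beta^++2t\chi_{\{|\beta|\le t\}}$. Finally, $|\{|\beta|\le t\}\cap B_R|\le CtR^{n-1}$.
\end{proof}

For a family $f=(f_{ij})_{i\ne j\le m}$ of functions on the faces, with $f_{ji}=-f_{ij}$, let
\[
\|f\|^2:=\sum_{i<j}\int_{C_{ij}}f_{ij}^2\,g_1\,d\Hn.
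\]
We denote by $\mathcal V$ the space of such families with $\|f\|+\|\nabla f\|<\infty$, whose traces satisfy
\begin{equation}\label{COCYCLE}
f_{ij}+f_{jk}+f_{ki}=0\qquad\text{on each \emph{ridge} } C_i\cap C_j\cap C_k.
\end{equation}

\begin{lemma}\label{LINEAR}
Let $R_k\to\infty$ and $\e_k\searrow0$. Let $\fr_k$ be frames with $|a_k|\le R_k$ and $\sup_kX^*(R_k,\fr_k)/\e_k<\infty$. Dilate and rotate so that $R_k=1$ and the simplex $u$ is fixed, and omit the index $k$; thus $\ell\to0$. Then
\begin{equation}\label{L0}
\sT(1)\le\sH(1)\le\sD(1)+o(\e^2).
\end{equation}
Along a subsequence, there is $f\in\mathcal V$ such that, for $i\le m$,
\begin{equation}\label{L1}
\frac{\chi_{U_i}-\chi_{C_i}}\e\rightharpoonup\sum_{j\ne i}f_{ij}\,\Hn\res C_{ij}
\end{equation}
as measures, and
\begin{equation}\label{L2}
\frac{\sD(1)}{\e^2}\to\frac12\|f\|^2,\qquad\|\nabla f\|\le\|f\|.
\end{equation}
\end{lemma}

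\begin{proof}
Formula \eqref{L0} follows from \eqref{CACC} and \eqref{COMP}.

We regard $\mu_{ij}$ and $\mu_i$ as measures on the endpoints $\tilde p$, so that $D\chi_{U_i}=-\nu\mu_i$. The two endpoints of a translated bridge are at distance $\ell|w|\le2\ell$. We write $\lesssim$ for inequalities on an arbitrary fixed ball $B$, with constants independent of $k$. The hypothesis, \eqref{GROWTH} and \eqref{L0} give
\begin{equation}\label{BDS}
\mu_i(B)\lesssim1,\qquad\int_B|w|^2\,d\mu_i\lesssim\e^2,\qquad\int_{U_i\cap B}\delta_i\lesssim\e^2,\qquad|H\cap B|\lesssim\ell\e^2.
\end{equation}

If $i>m$, then $|w|\ge\frac14$ on all the bridges of type $(i,j)$, so $\mu_i(B)\lesssim\e^2$. Also $|U_i\cap B|\to0$, since $\delta_i=h>0$ almost everywhere. By the relative isoperimetric inequality,
\begin{equation}\label{EXTRA}
\mu_i(B)\lesssim\e^2\quad\text{and}\quad|U_i\cap B|=o(\e^2)\qquad\text{for } i>m.
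\end{equation}
If $i\le m$, then on all the bridges that start from $U_i$,
\begin{equation}\label{HALF}
\big|u_i\cdot\nu+\tfrac12\big|\le C|w|.
\end{equation}

\smallskip
{\bf Step 1: large heights are negligible.} Fix distinct $i,j\le m$. Let $t:=e_{ij}\cdot x$, so that $t^+\le\delta_i$, and let $\zeta$ be a cutoff function. We test Proposition~\ref{FIRST}(i) with $-\zeta\,(t^+)^2u_i$. By \eqref{HALF}, $-u_i\cdot\nu\ge\frac14-C|w|^2$. So \eqref{BDS} yields
\begin{equation}\label{HEIGHT}
\int_B(t^+)^2\,d\mu_i\lesssim\e^2,\qquad\text{and hence}\qquad\int_Bt^+|w|\,d\mu_i\lesssim\e^2.
\end{equation}
Next we test with $\zeta\,\phi(t)\,e_{ij}$, where $\phi$ approximates $\chi_{(\tau,\infty)}$. For almost every $\tau>0$ we get
\[
\sigma(\tau):=\Hn\big(U_i\cap B\cap\{t=\tau\}\big)\lesssim\mu_i\big(2B\cap\{t\ge\tau\}\big)+\big|U_i\cap2B\cap\{t\ge\tau\}\big|\lesssim\frac{\e^2}{\tau^2}.
\]

Let $\xi\in C_{ij}$ with $|\xi|\le1$. Then $\xi\cdot e_{ij'}\le0$ for all $j'\le N$, and so $\partial_\xi\chi_{U_i}\ge-|\xi|\,|w|\,\mu_i$. Translation by $\xi$ preserves $t$. Therefore, by \eqref{HEIGHT},
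\[
\int_{U_i\cap B}t^+\big(1-\chi_{U_i}(x+\xi)\big)\,dx\lesssim|\xi|\,\e^2.
\]
We average over $\xi\in C_{ij}\cap B_\eta$, with $\eta\le1$. The average of $\chi_{U_i}(x+\xi)$ is at most $C\eta^{1-n}\sigma(t)$, where $\sigma$ is taken on a larger ball. Thus, for $\Lambda\ge1$,
\[
\int_{U_i\cap B\cap\{t>\Lambda\e\}}t\lesssim\eta\,\e^2+\eta^{1-n}\int_{\Lambda\e}^\infty\tau\,\sigma(\tau)^2\,d\tau\lesssim\big(\eta+\eta^{1-n}\Lambda^{-2}\big)\e^2.
\]
We choose $\eta=\Lambda^{-2/n}$ and sum over $j$, obtaining
\begin{equation}\label{TAIL}
\int_{U_i\cap B\cap\{\delta_i>\Lambda\e\}}\delta_i\lesssim\Lambda^{-2/n}\e^2.
\end{equation}

\smallskip
{\bf Step 2: the limit on a face.} Let $\omega$ be an $(n-1)$-dimensional ball, compactly contained in the relative interior of $C_{ij}$. Let $Q:=\{y+te_{ij}: y\in\omega,\ |t|<\kappa\}$, with $\kappa$ small. In $Q$ we have $\delta_i=t^+$ and $\delta_j=t^-$. For $j'\le m$ different from $i$ and $j$, the function $e_{j'i}\cdot x$ is bounded below by a positive constant near $Q$. By \eqref{BDS}, \eqref{EXTRA} and \eqref{HEIGHT},
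\begin{equation}\label{TWO}
|Q\setminus(U_i\cup U_j)|\lesssim\e^2,\qquad(\mu_i-\mu_{ij})(Q)\lesssim\e^2,\qquad\int_Q|\nu-e_{ij}|^2\,d\mu_i\lesssim\e^2.
\end{equation}

Consider the stretched sets $W:=\{(y,\tau): y+\e\tau e_{ij}\in U_i\cap Q\}$, inside $\omega\times(-\kappa/\e,\kappa/\e)$. The total mass of $D_y\chi_W$ is at most $\e^{-1}\int_Q|\nu-e_{ij}|\,d\mu_i\lesssim1$. The total mass of $D_\tau\chi_W$ is bounded, and that of its positive part is $O(\e^2)$. Hence, along a subsequence, $W$ converges in $L^1_{\rm loc}(\omega\times\R)$ to a subgraph $\{\tau<f_{ij}(y)\}$.

By \eqref{BDS}, $f_{ij}^+\in L^2(\omega)$. By the first bound in \eqref{TWO}, $f_{ji}=-f_{ij}$. A diagonal argument defines $f$ on all the faces.

\smallskip
{\bf Step 3: proof of \eqref{L1} and convergence of $\sD$.} We split $(U_i\setminus C_i)\cap B$ into three parts.
\begin{itemize}
\item The part where $\delta_i>\Lambda\e$ has volume $O(\e/\Lambda)$, and it is controlled by \eqref{TAIL}.
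\item The part where $\delta_i\le\Lambda\e$ that lies within distance $\eta$ of the ridges has volume $O(\Lambda\e\eta)$.
\item For large $k$, the rest is covered by finitely many cylinders as in Step~2.
\end{itemize}
Letting $k\to\infty$, then $\eta\to0$, and then $\Lambda\to\infty$, we find that
\[
\e^{-1}\chi_{U_i\cap C_j}\rightharpoonup f_{ij}^+\,\Hn\res C_{ij},\qquad\e^{-2}\delta_i\,\chi_{U_i\cap C_j}\rightharpoonup\tfrac12(f_{ij}^+)^2\,\Hn\res C_{ij}
\]
as measures on $\R^n$. By \eqref{BDS} and \eqref{EXTRA}, this gives \eqref{L1}. It also gives the first formula in \eqref{L2}, because the bound on $X^*$ makes the Gaussian tails negligible.

\smallskip
{\bf Step 4: the gradient.} Testing with $\zeta u_i$ and using \eqref{HALF}, we see that $\mu_i\rightharpoonup\Hn\res\partial C_i$. So, for $i,j\le m$, every limit of $\mu_{ij}$ is at most $\Hn\res C_{ij}$. By the Cauchy--Schwarz inequality, along a subsequence,
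\[
\e^{-1}w\,\mu_{ij}\rightharpoonup G_{ij}\,\Hn\res C_{ij},\qquad\text{with}\quad\|G\|^2\le\liminf\e^{-2}\langle g_1|w|^2\rangle\le2\liminf\e^{-2}\sT(1).
\]
If $V\in C^1_c(Q,\R^n)$ is orthogonal to $e_{ij}$, then \eqref{TWO} gives
\[
\int(\chi_{U_i}-\chi_{C_i})\dv V=\int V\cdot w\,d\mu_{ij}+O(\e^2).
\]
In the limit, $\int_{C_{ij}}f_{ij}\dv V=\int_{C_{ij}}V\cdot G_{ij}$. That is, $-\nabla f_{ij}$ is the tangential part of $G_{ij}$. Together with \eqref{L0}, this proves that $\|\nabla f\|\le\|f\|$.

\smallskip
{\bf Step 5: the condition on the ridges.} Let $\zeta$ be supported near a point in the relative interior of $C_1\cap C_2\cap C_3$. Let $\mathcal R$ be the skew-symmetric map that rotates the plane spanned by $e_{12}$ and $e_{23}$ by a right angle, and vanishes on its orthogonal complement. We apply \eqref{ID} with $V_i:=\zeta\,\mathcal Ru_i$. Since $\mathcal Re_{ij}\cdot e_{ij}=0$, we have $\sum_{i\le m}\int_{C_i}\dv V_i=0$, and therefore
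\[
\sum_{i\le m}\int(\chi_{U_i}-\chi_{C_i})\,\mathcal Ru_i\cdot\nabla\zeta=-\int\zeta\,\mathcal Re_{ij}\cdot w\,d\mu+O(\ell\e).
\]
We divide by $\e$ and pass to the limit, using \eqref{L1}, \eqref{EXTRA} and Step~4. We obtain
\[
\sum_{(i,j)=(1,2),(2,3),(3,1)}\int_{C_{ij}}\mathcal Re_{ij}\cdot\nabla(\zeta f_{ij})\,d\Hn=0.
\]
Up to a common sign, the three vectors $\mathcal Re_{ij}$ are the conormals of the three faces. Hence $f_{12}+f_{23}+f_{31}=0$ on the ridge. The other ridges are treated in the same way.
\end{proof}

The next lemma says that translations and rotations are the only low modes of the cone. For the related integrability of polyhedral cones, see \cite{CES}.

\begin{lemma}\label{POINC}
Let $m\le4$ and $f\in\mathcal V$. Suppose that $\|\nabla f\|\le\|(f_{ij}-c\cdot e_{ij})\|$ for every $c\in\R^n$. Then $f_{ij}(x)=(c+\Omega x)\cdot e_{ij}$ for some $c\in\R^n$ and some skew-symmetric matrix $\Omega$.
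\end{lemma}

\begin{proof}
We may assume that $f$ is orthogonal to the constant families $c\cdot e_{ij}$. It suffices to prove that then $\|\nabla f\|\ge\|f\|$, with equality only if $f_{ij}=\Omega x\cdot e_{ij}$. We use the Gaussian Poincar\'e inequality in Euclidean space: it has constant one, and among functions of zero mean only the linear ones give equality.

Let first $m=3$ and $n=2$. We identify the three half-lines, and we split $(f_{12},f_{23},f_{31})$ into its average and a remainder with zero sum. By \eqref{COCYCLE} the average vanishes at the origin, and we extend it as an odd function. The components of the remainder have zero mean, and we extend them as even functions. The inequality follows. Equality forces the remainder to vanish and the average to be a multiple of $|x|$, which corresponds to a rotation.

Let now $m=4$ and $n=3$. The faces are cones over six arcs of length $L:=\arccos(-\frac13)$, which form the complete graph on four vertices. We regard $f_{ij}$ as a flow along its arc, in the direction that leaves $C_i$ on the left. Then \eqref{COCYCLE} says that the total outflow at each vertex is zero.

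Consider the eigenfunctions $\psi$ of the form $\int|\psi'|^2$ on such flows. They solve $-\psi''=\alpha^2\psi$ on each arc. The derivative $\psi'$ does not depend on the orientation, and the natural boundary condition says that it is continuous at the vertices.

If $\alpha=0$, then $\psi$ is constant on each arc, and \eqref{COCYCLE} gives $\psi_{ij}=c\cdot e_{ij}$. If $0<\alpha L<\pi$, then $\psi$ is determined by the values $\beta_v$ of $\psi'$ at the vertices, and the outflow condition reads
\[
\sum_{v'\ne v}\beta_{v'}=3\cos(\alpha L)\,\beta_v.
\]
The adjacency matrix of the graph has the eigenvalues $3$ and $-1$, the latter with multiplicity three. So $\alpha=1$, with multiplicity at most three. The families $\Omega x\cdot e_{ij}$ are eigenfunctions with $\alpha=1$ and form a three-dimensional space, so there are no others. All the remaining eigenvalues satisfy $\alpha\ge\pi/L>1$.

We expand $f$ in these eigenfunctions. A coefficient $\gamma(\rho)$, with $\rho=|x|$, contributes
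\[
\int_0^\infty\Big(\gamma'^2+\frac{\alpha^2}{\rho^2}\gamma^2-\gamma^2\Big)\rho\,e^{-\rho^2/2}\,d\rho
\]
to $\|\nabla f\|^2-\|f\|^2$. We apply the Poincar\'e inequality in $\R^2$ to the zero-mean function $\gamma(\rho)$ if $\alpha=0$, and to $\gamma(\rho)\cos\vartheta$ if $\alpha\ge1$. It shows that this contribution is positive, unless $\gamma=0$, or $\alpha=1$ and $\gamma$ is a multiple of $\rho$. This settles the case $n=3$.

In general, we use coordinates $x'$ in the span of the $u_i$ and $y$ in its orthogonal complement. For each $y$, let $f^0_{ij}=c(y)\cdot e_{ij}$ be the orthogonal projection of $f(\cdot,y)$ on the constant families, with $c(y)$ in the span of the $u_i$. Let $f^1:=f-f^0$, which vanishes if $m=2$. Since $c$ has zero mean, the previous cases give
\[
\|\nabla f\|^2=\|\nabla_{x'}f^1\|^2+\|\nabla_yf^1\|^2+\|\nabla_yf^0\|^2\ge\|f^1\|^2+\|f^0\|^2=\|f\|^2.
\]
If equality holds, then $f^1_{ij}=\Omega_0x'\cdot e_{ij}$, with $\Omega_0$ skew-symmetric and independent of $y$, and $c(y)=By$ is linear. We take $\Omega:=\Omega_0+B-B^T$.
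\end{proof}

\section{Class~A minimizers -- Proofs of Theorems~\ref{CLASS} and~\ref{RIGID} and of Corollary~\ref{LOCAL}}\label{S6}

\begin{lemma}\label{DECAY}
Suppose that one blow-down is a simplicial cone with $m\in\{2,3,4\}$ cells. Then there are $\vartheta\in(0,1)$, $\e_0>0$ and $R_0\ge\ell/\vartheta$ with the following property. If $R\ge R_0$, $|a|\le R$ and $0<X^*(R,\fr)\le\e_0$, then there is a frame $\fr'$ with
\[
|a'|\le\vartheta R\qquad\text{and}\qquad X^*(\vartheta R,\fr')\le\tfrac12X^*(R,\fr).
\]
\end{lemma}

\begin{proof}
The number $\vartheta$ is fixed below, in terms of $n$ and $N$ only. Suppose that the claim fails for sequences $R_k\to\infty$ and $\fr_k$, with $\e_k:=X^*(R_k,\fr_k)\to0$.

We may assume that $a_k$ lies in the span of the simplex of $\fr_k$. Along a subsequence, these simplices converge, $a_k/R_k\to a_\infty$, and $A/R_k$ converges to a conical partition $\cF$. Since the excess tends to zero, $F_i=a_\infty+C_i$ for $i\le m$. As $\cF$ is conical, the cells $C_i$ are invariant under translation by $a_\infty$. This forces $a_\infty=0$, so that $a_k=o(R_k)$.

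We normalize as in Lemma~\ref{LINEAR}, and we let $f$ be the limit given there. By \eqref{COMP} and \eqref{L2}, $\|f\|\le C$. For $c\in\R^n$ and a skew-symmetric matrix $\Omega$, consider the frames
\[
\fr':=(e^{\e\Omega}u,\ a+\e c).
\]
By Lemma~\ref{FRAME}, $X^*(1,\fr')\le C(1+|c|+|\Omega|)\e$, so Lemma~\ref{LINEAR} applies to $\fr'$ as well. The sets $U_i$ of the new frame, rotated by $e^{-\e\Omega}$, are the images of the old ones under rigid motions $x\mapsto x-\e(c+\Omega x)+o(\e)$. By \eqref{L1} and the divergence theorem, the new limit is
\[
f_{ij}-(c+\Omega x)\cdot e_{ij}.
\]

Taking $\Omega=0$ and using \eqref{L2}, we see that $f$ satisfies the hypothesis of Lemma~\ref{POINC}. So we can choose $c$ and $\Omega$ for which the new limit vanishes. Since $\|f\|\le C$, we can do so with $|c|+|\Omega|\le C$. For this choice,
\[
X^*(1,\fr')\le C_1\e,\qquad\text{with } C_1=C_1(n,N)\ge1.
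\]
Moreover, \eqref{L0}, \eqref{L2} and \eqref{COMP} give $X(1,\fr')=o(\e)$. Hence $X(s,\fr')=o(\e)$ uniformly for $s\in[\vartheta,1]$, and
\[
X^*(\vartheta,\fr')\le o(\e)+\vartheta^{1/4}X^*(1,\fr')\le\big(C_1\vartheta^{1/4}+o(1)\big)\e.
\]
Also $a'\to0$. With $\vartheta:=(4C_1)^{-4}$, this is a contradiction for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{RIGID}]
If $m=1$, then Lemma~\ref{BLOW} and Theorem~\ref{MONO} give $|S|=0$. Since $S$ is open, it is empty, and one of the cores is $\R^n$.

Let $m\ge2$, and let $A/R_k$ converge to the simplicial cone with vertices $u$. For the frame $(u,0)$ and each fixed $s\ge1$, we have $\sD(sR_k)\to0$. Since $\sT$ is bounded, \eqref{CACC} gives $\sT(sR_k)\to0$, and so $X(sR_k,(u,0))\to0$. The excess is bounded too, and therefore $X^*(R_k,(u,0))\to0$.

We claim that there is a frame $\fr$ with $X(s,\fr)=0$ for all $s$. For large $k$, we apply Lemma~\ref{DECAY} repeatedly, starting from the radius $R_k$. If $X^*$ vanishes at some step, the claim holds. Otherwise we reach a radius in $[\vartheta R_0,R_0)$, and a frame $\fr_k$ with $|a_k|\le R_0$ such that
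\[
X(s,\fr_k)\le\Big(\frac s{\vartheta R_0}\Big)^{1/4}X^*(R_k,(u,0))\qquad\text{for all } s\ge R_0.
\]
A subsequence of $\fr_k$ converges, and by Lemma~\ref{FRAME} its limit satisfies the claim.

For this frame $\sT=\sD=0$, and so $|H|=0$ by \eqref{CACC}. Hence, up to null sets, $U_i=C_i$ for $i\le m$ and $U_i=\varnothing$ for $i>m$. Since the cores are closed, $A_i\supseteq a+\ell u_i+C_i$ for $i\le m$. By \eqref{TIGHT}, the cores contain no other points. Finally $E_i\supseteq A_i\oplus B_r$, so $\cE$ is a standard junction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{CLASS}]
By Lemma~\ref{BLOW}, $\cE$ has a blow-down, which is a conical partition minimizing the classical perimeter. In dimension $n\le3$, every such partition is, up to relabeling, a simplicial cone with at most $n+1$ cells. For $n=3$ this is Taylor's classification of minimal cones \cite{T}; see \cite[Section~3.1]{CES} for its application to clusters. For $n=2$, see \cite[Chapter~30]{Ma}. The result now follows from Theorem~\ref{RIGID}.
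\end{proof}

\begin{proof}[Proof of Corollary~\ref{LOCAL}]
We may take $r=1$ and $x_0=0$. Suppose that the statement fails for a sequence of minimizers in $B_k$, with cores $A^k$. By the local form of Proposition~\ref{FIRST}, the cores have locally bounded perimeters. So a subsequence converges in $L^1_{\rm loc}$ to a family $A^0$. We replace each $A_i^0$ by the support of the measure $\chi_{A_i^0}\,dx$. Then $A^0$ is closed and separated.

Let $A'$ be a separated family that agrees with $A^0$ outside $B_\rho$. We apply \eqref{GLUE} to $A^k$ and $A'$, and let $k\to\infty$. The last term tends to zero, so $A^0$ satisfies \eqref{MAX} in every ball. This is all that was used in the proof of Theorem~\ref{CLASS}. Hence $A^0$ is the family of cores of a standard junction.

Suppose that points $x_k\in A_i^k$ converge to some $x\notin A_i^0$. By \eqref{TIGHT}, $x$ is at distance less than $\ell$ from a point of some $A_j^0$, with $j\ne i$. Every neighborhood of that point meets $A_j^k$ for large $k$, which contradicts separation. Thus, for large $k$, each $A_i^k$ lies locally in an arbitrarily small neighborhood of $A_i^0$.

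A point of $A_i^0\ominus B_\eta$ is at distance at least $\ell+\eta$ from the other sets $A_j^0$. So, if it lies in $B_{1/\eta}$, its distance from the other sets $A_j^k$ is more than $\ell$ for large $k$. By \eqref{FULL}, it belongs to $A_i^k$. Both inclusions therefore hold for large $k$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} N. D. Alikakos and Z. Geng, \emph{On the triple junction problem without symmetry hypotheses}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{BKLMP} M. Barchiesi, S. H. Kang, T. M. Le, M. Morini and M. Ponsiglione, \emph{A variational model for infinite perimeter segmentations based on Lipschitz level set functions: denoising while keeping finely oscillatory boundaries}, Multiscale Model. Simul. 8 (2010).

\bibitem{BCG} A. Braides, S. Conti and A. Garroni, \emph{Density of polyhedral partitions}, Calc. Var. Partial Differential Equations 56 (2017).

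\bibitem{BGM} L. Bungert, N. Garc\'ia Trillos and R. Murray, \emph{The geometry of adversarial training in binary classification}, Inf. Inference 12 (2023); arXiv:2111.13613.

\bibitem{CDNV} A. Cesaroni, S. Dipierro, M. Novaga and E. Valdinoci, \emph{Minimizers for nonlocal perimeters of Minkowski type}, Calc. Var. Partial Differential Equations 57 (2018); arXiv:1704.03195.

\bibitem{CN} A. Cesaroni and M. Novaga, \emph{Nonlocal minimal clusters in the plane}, Nonlinear Anal. 199 (2020); arXiv:1910.03429.

\bibitem{CMP} A. Chambolle, M. Morini and M. Ponsiglione, \emph{A nonlocal mean curvature flow and its semi-implicit time-discrete approximation}, SIAM J. Math. Anal. 44 (2012).

\bibitem{CES} M. Colombo, N. Edelen and L. Spolaor, \emph{The singular set of minimal surfaces near polyhedral cones}, J. Differential Geom. 120 (2022); arXiv:1709.09957.

\bibitem{CM} M. Colombo and F. Maggi, \emph{Existence and almost everywhere regularity of isoperimetric clusters for fractional perimeters}, Nonlinear Anal. 153 (2017); arXiv:1605.05641.

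\bibitem{D} G. David, \emph{H\"older regularity of two-dimensional almost-minimal sets in $\R^n$}, Ann. Fac. Sci. Toulouse Math. 18 (2009).

\bibitem{GJK} N. Garc\'ia Trillos, M. Jacobs and J. Kim, \emph{The multimarginal optimal transport formulation of adversarial multiclass classification}, J. Mach. Learn. Res. 24 (2023).

\bibitem{G} Z. Geng, \emph{Classification of minimizing solutions to a two-dimensional Allen--Cahn system}, arXiv:2607.19671.

\bibitem{LM} G. Lawlor and F. Morgan, \emph{Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms}, Pacific J. Math. 166 (1994).

\bibitem{Ma} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{Mc} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. 128 (1997).

\bibitem{Mo} L. Modica, \emph{Monotonicity of the energy for entire solutions of semilinear elliptic equations}, in: Partial differential equations and the calculus of variations, Vol.~II, Birkh\"auser, 1989.

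\bibitem{PJ} M. S. Pydi and V. Jog, \emph{Adversarial risk via optimal transport and optimal couplings}, IEEE Trans. Inform. Theory 67 (2021).

\bibitem{SS} \'E. Sandier and P. Sternberg, \emph{Allen--Cahn solutions with triple junction structure at infinity}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{Si} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).

\bibitem{St} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem{T} J. E. Taylor, \emph{The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces}, Ann. of Math. 103 (1976).

\bibitem{W} G. S. Weiss, \emph{A homogeneity improvement approach to the obstacle problem}, Invent. Math. 138 (1999).

\end{thebibliography}

\end{document}
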